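\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Uniform boundedness from the $abcd$-conjecture]{A short proof of uniform boundedness and the Dynamical Lang Conjecture under the $abcd$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Looper showed that the $abcd$-conjecture implies uniform boundedness of preperiodic points, and a dynamical form of Lang's height conjecture, for polynomials over a number field or a function field of characteristic zero. We give a short, elementary proof of both results. It uses no potential theory and no description of the dynamics at the bad places, and it applies equally to all rational maps of $\PP^1$.
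\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree $d\ge2$ over a number field $K$, with canonical height $\hat h_f$. Only finitely many $K$-rational points are preperiodic under $f$, and $\hat h_f$ is bounded away from zero on the others. Both facts are expected to hold uniformly in $f$. For the first, the expectation is due to Morton and Silverman.

\begin{conj}[Uniform Boundedness Conjecture \cite{MS94}]\label{conj:UBC}
The number of $K$-rational preperiodic points of a morphism $\PP^N\to\PP^N$ of degree $d\ge2$ over a number field $K$ is bounded in terms of $d$, $N$ and $[K:\QQ]$.
\end{conj}

For the second, it is Silverman's Dynamical Lang Conjecture \cite[Conjecture 4.98]{Silverman}, according to which the least positive value of $\hat h_f$ on $\PP^1(K)$ grows with the arithmetic complexity of $f$. We measure this complexity by
\[\hmin(f)=\min_{\phi\in\PGL_2(K)}h(\phi f\phi^{-1}),\]
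where $h(f)$ is the Weil height of the coefficient vector of $f$. We prove the following two theorems, in which $K$ is a number field or a one-dimensional function field of characteristic zero.

\begin{thm}\label{thm:UBC}
Suppose that the $abcd$-conjecture (Conjecture \ref{conj:abcd}) holds for $K$, and let $d\ge2$. There is a $B=B(d,K)$ such that every $f\in K(z)$ of degree $d$, non-isotrivial if $K$ is a function field, has at most $B$ preperiodic points in $\PP^1(K)$.
\end{thm}

\begin{thm}\label{thm:Lang}
Suppose that the $abcd$-conjecture holds for $K$, and let $d\ge2$. There is a $\kappa=\kappa(d,K)>0$ such that, for every $f\in K(z)$ of degree $d$ and every $x\in\PP^1(K)$ with $\hat h_f(x)\ne0$,
\[\hat h_f(x)\ge\kappa\,(1+\hmin(f)).\]
If $f$ is a polynomial with critical height $\hcrit(f)$, then also $\hat h_f(x)\ge\kappa\max\{1,\hcrit(f)\}$.
\end{thm}

For polynomials, Theorem \ref{thm:UBC} and the last assertion of Theorem \ref{thm:Lang} are the main results of Looper \cite[Theorems 1.2 and 1.3]{Looper}, proved there under the same hypothesis; see also the survey \cite{ZhangSurvey}. Her proof rests on a quantitative equidistribution theorem that is uniform over all polynomials of degree $d$. It is obtained from potential theory on the Berkovich line and a compactness argument over the possible shapes of the filled Julia set, and the archimedean places and those of small residue characteristic are treated separately. Our purpose is to give a simpler proof. Apart from the $abcd$-conjecture, we use only linear algebra and the basic properties of heights and resultants. The extension to rational maps, which to our knowledge is new, takes no extra work.

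The proof has three steps. Choose the coordinate so that $h(f)=\hmin(f)$, put $H=1+h(f)$, and suppose that $f$ has many rational points of small canonical height.
\begin{enumerate}
\item The $abcd$-conjecture implies that all but $O_{K,\epsilon}(1)$ solutions of the $S$-unit equation $u+u'=1$ have height at most $\epsilon$ times the logarithmic radical of $S$, uniformly in $S$ (Proposition \ref{prop:units}). The factor $\epsilon$ is gained by multiplying many solutions together. This step involves no dynamics.
\item A Vandermonde determinant shows that small points are rarely congruent at good places (Proposition \ref{prop:cong}). Their cross-ratios therefore solve $S$-unit equations in which $S$ has radical $O(H)$.
\item Hence, once three suitable small points are moved to $0,1,\infty$, most of the others have height $O(\epsilon H)$. Interpolating $f$ through $2d+1$ of them gives a conjugate of height $O(\epsilon H)+O(1)$. This contradicts the choice of coordinate unless $H$ is bounded.
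\end{enumerate}

Several ingredients come from earlier work. From \cite{LooperUni,Looper} we take the plan of showing that differences of small points are supported mostly at the bad places, and of building from them an $abcd$-tuple outside the exceptional set. The use of cross-ratios for this purpose is from \cite{Looper}, where the suggestion is credited to Benedetto. The determinant in the second step is Baker's \cite[\S2.2]{Baker}, and has its origins in \cite[Lemma 4.1]{Benedetto} and \cite{BR}. Unit equations have long been used to study preperiodic points; see for instance \cite{MS95,Canci}. The departure from \cite{Looper} lies in the first and third steps, which together take the place of equidistribution.

The model for results of this kind is the theorem of Hindry and Silverman \cite{HS} that Szpiro's conjecture implies Lang's conjecture for elliptic curves. Unconditional bounds depending on the number of bad places are given by Benedetto \cite{Benedetto} for polynomials and by Yap \cite{Yap} for rational maps. Uniform boundedness is known unconditionally for $z^d+c$ with $d\ge4$ over a fixed number field \cite{Zhang}, and along one-parameter families over complex function fields \cite{DP,JX}. We do not revisit the results of \cite{LooperUni,Looper} on $z^d+c$ that require only the $abc$-conjecture.

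\section{Background}

\subsection{Notation}
Our normalizations follow \cite{Looper}.

\medskip
\begin{tabular}{r p{12cm}}
$K$ & a number field, or a finite extension of $k(t)$, where $k$ has characteristic zero and is the full constant field of $K$\\
$F$ & $\QQ$ or $k(t)$, respectively\\
$\delta$ & $1$ or $0$, respectively\\
$M_K$ & the places of $K$, with $|\cdot|_v$ extending a standard absolute value of $F$\\
$M_K^0$ & the non-archimedean places (all places, if $K$ is a function field)\\
$r_v$ & $[K_v:F_v]/[K:F]$\\
$N_v$ & $-r_v\log|\pi_v|_v$, where $\pi_v$ is a uniformizer at $v\in M_K^0$\\
$\rad(S)$ & $\sum_{v\in S}N_v$, for a finite set $S\subseteq M_K^0$\\
$\|z\|_v$ & $\max_i|z_i|_v$, for a vector $z=(z_i)$
\end{tabular}
\medskip

The height of a nonzero vector $z$, or of the projective point it represents, is $h(z)=\sum_{v\in M_K}r_v\log\|z\|_v$. It extends to points over $\overline K$ in the usual way. For $u\in K^*$, the product formula gives
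\begin{equation}\label{eq:L1}
h(u):=h([u:1])=\frac12\sum_{v\in M_K}r_v\bigl|\log|u|_v\bigr|.
\end{equation}
If $K$ is a function field, then each $N_v$ and the height of each $K$-rational point is an integer multiple of $1/[K:F]$, and the $K$-rational points of height zero are those defined over $k$. An \emph{$S$-unit} is an element $u\in K^*$ with $|u|_v=1$ for all $v\in M_K^0\setminus S$.

\subsection{The $abcd$-conjecture}
For $P=[z_1:\dots:z_n]$ with all $z_i\in K^*$, let $\rad(P)$ be the sum of $N_v$ over the places $v\in M_K^0$ at which $|z_1|_v,\dots,|z_n|_v$ are not all equal.

\begin{conj}[The $abcd$-conjecture {\cite[Conjecture 2.1]{Looper}}]\label{conj:abcd}
Let $n\ge3$ and $\epsilon>0$, and let $\mathcal H\subseteq\PP^{n-1}$ be the hyperplane $Z_1+\dots+Z_n=0$. There exist a Zariski closed set $\mathcal Z\subsetneq\mathcal H$ and a constant $C$, depending only on $K$, $n$ and $\epsilon$, such that
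\[h(P)<(1+\epsilon)\rad(P)+C\]
for all $P\in\mathcal H(K)\setminus\mathcal Z$ with no zero coordinate.
\end{conj}

The case $n=3$ is the $abc$-conjecture. The general case follows from Vojta's conjecture with truncated counting function \cite{Vojta}, as explained in \cite{LooperUni}. We will need only $\epsilon=1$.

\subsection{Heights of rational maps}
We collect three routine estimates. The first is a form of Liouville's inequality.

\begin{lem}\label{lem:Liouville}
Let $Q$ be a polynomial with integer coefficients in the entries of $n$ vectors, homogeneous of degree $e$ in each vector. Let $L$ bound the sum of the absolute values of its coefficients. Given nonzero vectors $z_1,\dots,z_n$ over $K$ with $Q(z_1,\dots,z_n)\ne0$, put
\[\mu_v=r_v\log\frac{\|z_1\|_v^e\cdots\|z_n\|_v^e}{|Q(z_1,\dots,z_n)|_v}.\]
For $v\in M_K^0$, this is a non-negative integer multiple of $N_v$, unchanged by rescaling the $z_i$, and
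\[\sum_{v\in M_K^0}\mu_v\le e\sum_{i=1}^nh(z_i)+\log L.\]
\end{lem}

\begin{proof}
The first assertions follow from homogeneity and the ultrametric inequality. By the product formula, $\sum_{v\in M_K}\mu_v=e\sum_ih(z_i)$. At the archimedean places we have $\mu_v\ge-r_v\log L$, and their weights $r_v$ sum to $\delta\le1$.
\end{proof}

For $x,y\in\PP^1(K)$, write $x\equiv y\pmod v$ if $x$ and $y$ have the same reduction at $v\in M_K^0$. Taking $Q$ to be the $2\times2$ determinant gives, for $x\ne y$,
\begin{equation}\label{eq:pair}
\rad\{v\in M_K^0:x\equiv y\ (\mathrm{mod}\ v)\}\le h(x)+h(y)+\log2.
\end{equation}

Let $f\in K(z)$ have degree $d\ge2$. Lift it to a pair $\tilde f=(f_0,f_1)$ of coprime forms of degree $d$ in $K[X_0,X_1]$. Viewing $\tilde f$ as a vector of $2d+2$ coefficients defines $\|\tilde f\|_v$ and $h(f)$. The minimum defining $\hmin(f)$ is attained, by Northcott's theorem over a number field and by the discreteness of heights over a function field. In the latter case, $f$ is \emph{isotrivial} if it is conjugate over $\overline K$ to a map defined over $\overline k$. This certainly holds if $\hmin(f)=0$.

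The resultant $\Res(\tilde f)\ne0$ is the determinant of the $2d\times2d$ Sylvester matrix of $f_0$ and $f_1$. We call $v\in M_K^0$ \emph{good} if $|\Res(\tilde f)|_v=\|\tilde f\|_v^{2d}$, and we write $S_f$ for the set of remaining places of $M_K^0$. This notion depends on the coordinate. If $v$ is good and $\|\tilde f\|_v=1$, then the reductions of $f_0$ and $f_1$ have no common zero, so for $\tilde x\in K^2$,
\begin{equation}\label{eq:good}
\|\tilde x\|_v=1\quad\Longrightarrow\quad\|\tilde f(\tilde x)\|_v=1.
\end{equation}

The canonical height is $\hat h_f(x)=\lim_{j\to\infty}d^{-j}h(f^j(x))$. It vanishes at preperiodic points, and satisfies $\hat h_f\circ f=d\hat h_f$ and $\hat h_{\phi f\phi^{-1}}\circ\phi=\hat h_f$. When $f$ is a polynomial, its critical height is
\[\hcrit(f)=\sum_{v\in M_K}r_v\max_{f'(a)=0}\hat\lambda_v(a),\qquad\hat\lambda_v(a)=\lim_{j\to\infty}d^{-j}\log\max\{1,|f^j(a)|_v\}.\]

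\begin{lem}\label{lem:standard}
There is a constant $c=c(d)\ge1$ such that for every $f\in K(z)$ of degree $d$:
\begin{enumerate}
\item[(a)] $\rad(S_f)\le c\,(1+h(f))$;
\item[(b)] $|\hat h_f(x)-h(x)|\le c\,(\delta+h(f))$ for all $x\in\PP^1(\overline K)$;
\item[(c)] if $f$ is a polynomial, then $\hcrit(f)\le c\,(1+\hmin(f))$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Lemma \ref{lem:Liouville} with $Q=\Res$, $n=1$, $e=2d$ and $L=(2d)!$.

For (b), recall that for $i=0,1$ there is an identity $g_{i0}f_0+g_{i1}f_1=\Res(\tilde f)X_i^{2d-1}$, where the $g_{ij}$ are forms of degree $d-1$ whose coefficients are cofactors of the Sylvester matrix \cite[\S2.4]{Silverman}. At each place $v$ of a field over which a lift $\tilde x$ of $x$ is defined, we therefore have
\[|\Res(\tilde f)|_v\,\|\tilde f\|_v^{1-2d}\,\|\tilde x\|_v^d\ll\|\tilde f(\tilde x)\|_v\ll\|\tilde f\|_v\,\|\tilde x\|_v^d.\]
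The implied constants depend only on $d$, and equal $1$ if $v$ is non-archimedean. Taking logarithms and summing gives $|h(f(x))-dh(x)|\le(2d-1)h(f)+O_d(\delta)$, and (b) follows by telescoping.

For (c), let $\Lambda(g)$ be the sum of $\hat h_g$ over the critical points of a rational map $g$ of degree $d$. These points are the zeros of the Jacobian determinant of $\tilde g$, a nonzero form of degree $2d-2$ and height at most $2h(g)+O_d(1)$. So they too have height at most $2h(g)+O_d(1)$, and (b) gives $\Lambda(g)\ll_d1+h(g)$. As $\Lambda$ is invariant under conjugation, $\Lambda(f)\ll_d1+\hmin(f)$. Finally $\hcrit(f)\le\Lambda(f)$, because over a field containing the critical points, $\hat h_f(a)=\sum_vr_v\hat\lambda_v(a)$ is a sum of non-negative terms.
\end{proof}

\begin{lem}\label{lem:interp}
Let $f\in K(z)$ have degree $d$. Suppose that $2d+1$ distinct points $x\in\PP^1(K)$ satisfy $h(x)\le\eta$ and $h(f(x))\le\eta$. Then
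\[h(f)\le(2d+1)(d+1)\eta+\delta\log((2d+1)!).\]
\end{lem}

\begin{proof}
For each such $x$, choose lifts $\tilde x$ of $x$ and $\tilde y=(y_0,y_1)$ of $f(x)$. Consider the linear equation $y_1g_0(\tilde x)-y_0g_1(\tilde x)=0$ in the $2d+2$ coefficients of a pair $(g_0,g_1)$ of forms of degree $d$. If all $2d+1$ equations hold, then the form $f_1g_0-f_0g_1$ of degree $2d$ has $2d+1$ zeros and so vanishes. Since $f_0$ and $f_1$ are coprime, $(g_0,g_1)$ is then a scalar multiple of $\tilde f$. The system thus has rank $2d+1$, and $\tilde f$ is proportional to its vector of signed maximal minors. The row belonging to $x$ has $v$-adic norm $\|\tilde x\|_v^d\|\tilde y\|_v$, hence height at most $(d+1)\eta$. Expanding the minors gives the bound.
\end{proof}

\section{Large solutions of the unit equation}

This section contains our only use of Conjecture \ref{conj:abcd}. For a finite set $S\subseteq M_K^0$, let
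\[U_S=\{u\in K\setminus\{0,1\}: u\text{ and }1-u\text{ are $S$-units}\}.\]
This set is stable under $u\mapsto u^{-1}$. The $abc$-conjecture bounds the height of every $u\in U_S$ by roughly $\rad(S)$. We show that the $abcd$-conjecture gives a much better bound, with a number of exceptions that is bounded independently of $S$.

\begin{prop}\label{prop:units}
Suppose that Conjecture \ref{conj:abcd} holds for $K$, and let $\epsilon>0$. There is a positive integer $D=D(K,\epsilon)$ such that for every finite set $S\subseteq M_K^0$, fewer than $D$ elements $u\in U_S$ satisfy $h(u)>\epsilon\rad(S)$.
\end{prop}

We need the following consequence of Khintchine's inequality, whose classical fourth moment proof we include.

\begin{lem}\label{lem:signs}
For any $u_1,\dots,u_\ell\in K^*$, there are signs $\sigma_1,\dots,\sigma_\ell\in\{\pm1\}$ with
\[h(u_1^{\sigma_1}\cdots u_\ell^{\sigma_\ell})\ge\frac{h(u_1)+\dots+h(u_\ell)}{\sqrt{3\ell}}.\]
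\end{lem}

\begin{proof}
Choose the signs independently and uniformly at random, and let $X=\sum_i\sigma_ia_i$ with $a_i$ real. Expanding gives $\EE X^2=\sum_ia_i^2$ and $\EE X^4\le3(\EE X^2)^2$, while H\"older's inequality gives $(\EE X^2)^3\le(\EE|X|)^2\,\EE X^4$. Therefore
\[(\EE|X|)^2\ge\frac13\sum_ia_i^2\ge\frac1{3\ell}\Bigl(\sum_i|a_i|\Bigr)^2.\]
Take square roots, put $a_i=r_v\log|u_i|_v$, and sum over $v$. By \eqref{eq:L1}, the desired inequality holds on average over the signs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:units}]
Fix an integer $\ell\ge48/\epsilon^2$. Let $\mathcal Z\subsetneq\mathcal H\subseteq\PP^{\ell+1}$ and $C>0$ be given by Conjecture \ref{conj:abcd} with $n=\ell+2$ and with coefficient $2$ in front of the radical. For $\vec u=(u_1,\dots,u_\ell)\in\mathbb G_m^\ell$, put $t_j=u_1\cdots u_j$ and
\[P(\vec u)=[-1:1-t_1:t_1-t_2:\dots:t_{\ell-1}-t_\ell:t_\ell]\in\mathcal H.\]
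The partial sums of the coordinates recover the $t_j$, so $P$ is injective. Since $\mathcal H$ is irreducible of dimension $\ell$, it follows that $P^{-1}(\mathcal Z)$ is a proper closed subset of $\mathbb G_m^\ell$. For $\sigma\in\{\pm1\}^\ell$, write $\vec u^{\,\sigma}=(u_1^{\sigma_1},\dots,u_\ell^{\sigma_\ell})$. These finitely many maps $\vec u\mapsto\vec u^{\,\sigma}$ are automorphisms of $\mathbb G_m^\ell$. Hence there is a nonzero polynomial $G$ over $\overline K$, depending only on $K$ and $\ell$, such that
\[G(\vec u)\ne0\quad\Longrightarrow\quad P(\vec u^{\,\sigma})\notin\mathcal Z\text{ for every }\sigma.\]

Suppose that $\vec u\in U_S^\ell$ and $G(\vec u)\ne0$, and take $\sigma$ from Lemma \ref{lem:signs}. We have $\vec u^{\,\sigma}\in U_S^\ell$, so the identity $t_{j-1}-t_j=t_{j-1}(1-u_j)$, with $t_0=1$, shows that all coordinates of $P(\vec u^{\,\sigma})$ are $S$-units. The first coordinate is $-1$ and the last is $\prod_iu_i^{\sigma_i}$. Conjecture \ref{conj:abcd} now gives
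\[\sqrt{\ell/3}\,\min_ih(u_i)\le h\Bigl(\prod_iu_i^{\sigma_i}\Bigr)\le h(P(\vec u^{\,\sigma}))\le2\rad(S)+C.\]
By the choice of $\ell$, some coordinate $u$ of $\vec u$ therefore satisfies
\begin{equation}\label{eq:gain}
h(u)\le\frac\epsilon4\,(2\rad(S)+C).
\end{equation}
In other words, if $V$ is the set of $u\in U_S$ violating \eqref{eq:gain}, then $G$ vanishes on $V^\ell$. This forces $|V|\le\deg G$.

It remains to count the $u\in U_S$ that satisfy both \eqref{eq:gain} and $h(u)>\epsilon\rad(S)$. These two inequalities imply
\[\rad(S)<C/2\qquad\text{and}\qquad0<h(u)<\epsilon C/2.\]
Over a number field, Northcott's theorem bounds the number of such $u$. Over a function field, we have $|S|\le[K:F]\rad(S)$, and the orders of $u$ and $1-u$ at any place are at most $[K:F]h(u)$ in absolute value. So the number of possibilities for the pair of divisors of $u$ and $1-u$ is bounded in terms of $K$ and $\epsilon$. This pair determines $u$. Indeed, if $u'=\alpha u$ and $1-u'=\beta(1-u)$ with $\alpha,\beta\in k^*$, then $(\beta-\alpha)u=\beta-1$, and $\alpha=\beta=1$ because $u\notin k$.
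\end{proof}

\section{Congruences between small points}

Let $f\in K(z)$ have degree $d\ge2$. For distinct $x,y\in\PP^1(K)$, put
\[S(x,y)=\{v\in M_K^0\setminus S_f:x\equiv y\ (\mathrm{mod}\ v)\}.\]
Summing \eqref{eq:pair} over all pairs from a set of $n$ small points gives a bound of order $n^2(1+h(f))$. The next proposition replaces $n^2$ by $n\log n$. It plays the role of \cite[Proposition 5.1]{Looper}, and its proof is a global version of the argument of Baker \cite[\S2.2]{Baker}.

\begin{prop}\label{prop:cong}
Let $m\ge1$, and let $T\subseteq\PP^1(K)$ be a set of $n=d^m$ points. Then
\[\sum_{\{x,y\}\subseteq T}\rad(S(x,y))\le(d-1)\sum_{x\in T}\sum_{j=0}^{m-1}h(f^j(x))+\log(n!),\]
where the sum on the left is over unordered pairs of distinct points.
\end{prop}

\begin{proof}
Write $\tilde f^j=(p_j,q_j)$ for the $j$-th iterate of $\tilde f$, with $(p_0,q_0)=(X_0,X_1)$. The forms $p_j$ and $q_j$ are coprime of degree $d^j$. Consider the $n$ forms
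\[B_a=\prod_{j=0}^{m-1}p_j^{\,a_j}q_j^{\,d-1-a_j},\qquad a\in\{0,\dots,d-1\}^m,\]
each of degree $n-1$. They are linearly independent, by induction on $m$ starting from the empty product at $m=0$. Indeed, a linear relation can be written as
\[\sum_{i=0}^{d-1}A_i\,p_{m-1}^{\,i}q_{m-1}^{\,d-1-i}=0,\]
where each $A_i$ is a linear combination of the forms of level $m-1$, which have degree $d^{m-1}-1$. The first nonzero $A_i$ would be divisible by $p_{m-1}$, whose degree is larger. So all the $A_i$ vanish, and the relation is trivial by induction.

Lift each $x\in T$ to $\tilde x\in K^2$, and put $z_x=(B_a(\tilde x))_a\in K^n$. At every place $v$,
\begin{equation}\label{eq:norm}
\|z_x\|_v=\prod_{j=0}^{m-1}\|\tilde f^j(\tilde x)\|_v^{d-1},\qquad\text{so}\qquad h(z_x)=(d-1)\sum_{j=0}^{m-1}h(f^j(x)).
\end{equation}
Let $\gamma\ne0$ be the determinant of the matrix expressing the $B_a$ in terms of the monomials of degree $n-1$. By Vandermonde's formula,
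\begin{equation}\label{eq:vandermonde}
\det(z_x)_{x\in T}=\pm\gamma\prod_{\{x,y\}\subseteq T}\det(\tilde x,\tilde y)\ne0.
\end{equation}
Apply Lemma \ref{lem:Liouville} to the vectors $z_x$, with $Q=\det$, $e=1$ and $L=n!$. By \eqref{eq:norm}, the sum $\sum_{v\in M_K^0}\mu_v$ is at most the right-hand side of the desired inequality.

Now fix a good place $v$. Rescaling $\tilde f$ and the $\tilde x$ only rescales the $z_x$, so in computing $\mu_v$ we may assume that $\|\tilde f\|_v=1$ and that every $\|\tilde x\|_v=1$. Then $\|z_x\|_v=1$ by \eqref{eq:good} and \eqref{eq:norm}. Moreover, $\gamma$ and every $\det(\tilde x,\tilde y)$ are integral at $v$, and $\pi_v$ divides $\det(\tilde x,\tilde y)$ when $v\in S(x,y)$. Thus \eqref{eq:vandermonde} gives
\[\mu_v\ge N_v\cdot\#\bigl\{\{x,y\}\subseteq T:v\in S(x,y)\bigr\}.\]
Summing over the good places, and using $\mu_v\ge0$ for $v\in S_f$, finishes the proof.
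\end{proof}

\section{Proof of Theorems \ref{thm:UBC} and \ref{thm:Lang}}

We deduce both theorems from a single bound on the number of small points.

\begin{thm}\label{thm:combined}
Suppose that Conjecture \ref{conj:abcd} holds for $K$, and let $d\ge2$. There is a positive integer $n=n(d,K)$ for which the following is true. Let $f\in K(z)$ have degree $d$, with $\hmin(f)>0$ if $K$ is a function field. Then fewer than $n$ points $x\in\PP^1(K)$ satisfy
\begin{equation}\label{eq:small}
\hat h_f(x)\le\frac{1+\hmin(f)}n.
\end{equation}
\end{thm}

\begin{proof}
We first fix the constants. Let $c$ be as in Lemma \ref{lem:standard}, define $\epsilon>0$ by
\begin{equation}\label{eq:eps}
17c\,(2d+1)(d+1)\,\epsilon=\frac1{3[K:F]},
\end{equation}
and take $D=D(K,\epsilon)$ from Proposition \ref{prop:units}. Choose $m$ so large that $n=d^m$ satisfies
\begin{equation}\label{eq:m}
\lfloor n/2\rfloor\ge(d+1)(18cdm+1)D+2d+1.
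\end{equation}
If $K$ is a number field, we also require $n$ to exceed the number of points of $\PP^1(K)$ of height at most $2cH_0$, where $H_0=2+2\log((2d+1)!)$. This number is finite by Northcott's theorem. All of these choices depend only on $d$ and $K$.

The statement is invariant under conjugation by $\PGL_2(K)$, so we may assume that $h(f)=\hmin(f)$. Put $H=1+h(f)$, and suppose that at least $n$ points satisfy \eqref{eq:small}. Let $T_0$ consist of $\lfloor n/2\rfloor$ of them. By adding further such points, enlarge $T_0\cup f(T_0)$ to a set $T$ of exactly $n$ points. Every $x\in T$ has $\hat h_f(x)\le H/d^{m-1}$, so Lemma \ref{lem:standard}(b) gives
\begin{equation}\label{eq:orbit}
h(f^j(x))\le H+cH\le2cH\qquad(x\in T,\ 0\le j<m).
\end{equation}

\medskip\noindent\textbf{Choice of a new coordinate.}
By Proposition \ref{prop:cong} and \eqref{eq:orbit},
\[\sum_{\{x,y\}\subseteq T}\rad(S(x,y))\le2c(d-1)nmH+nm\log d\le3cdnmH.\]
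The mean of $\sum_{x\in T\setminus\{a\}}\rad(S(a,x))$ over $a\in T$ is therefore at most $6cdmH$. Let $a_1,a_2,a_3\in T$ be three distinct points at which this quantity is smallest. For $x$ in $T'=T\setminus\{a_1,a_2,a_3\}$, put $S_x=S(a_1,x)\cup S(a_2,x)\cup S(a_3,x)$. Then
\begin{equation}\label{eq:Sx}
\sum_{x\in T'}\rad(S_x)\le18cdmH.
\end{equation}
Put also $S_*=S_f\cup S(a_1,a_2)\cup S(a_1,a_3)\cup S(a_2,a_3)$. By Lemma \ref{lem:standard}(a), \eqref{eq:pair} and \eqref{eq:orbit},
\begin{equation}\label{eq:Sstar}
\rad(S_*)\le cH+3(4cH+\log2)\le16cH.
\end{equation}
Let $\phi\in\PGL_2(K)$ send $a_1,a_2,a_3$ to $0,1,\infty$. In terms of arbitrary lifts to $K^2$,
\[\phi(x)=\frac{\det(\tilde x,\tilde a_1)\det(\tilde a_2,\tilde a_3)}{\det(\tilde x,\tilde a_3)\det(\tilde a_2,\tilde a_1)},\qquad
1-\phi(x)=\frac{\det(\tilde x,\tilde a_2)\det(\tilde a_1,\tilde a_3)}{\det(\tilde x,\tilde a_3)\det(\tilde a_1,\tilde a_2)}.\]
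If $x\in T'$ and $v\in M_K^0\setminus(S_*\cup S_x)$, then $a_1,a_2,a_3,x$ are distinct modulo $v$. For lifts of $v$-adic norm $1$, all the determinants above are then $v$-adic units. Hence
\begin{equation}\label{eq:unit}
\phi(x)\in U_{S_*\cup S_x}\qquad(x\in T').
\end{equation}

\medskip\noindent\textbf{Most points have small height in the new coordinate.}
Let
\[E=\{x\in T:h(\phi(x))>17c\epsilon H\}.\]
As $0$, $1$ and $\infty$ have height zero, $E\subseteq T'$. We claim that
\begin{equation}\label{eq:E}
|E|<(18cdm+1)D.
\end{equation}
By \eqref{eq:Sx}, at most $18cdmD$ points $x\in T'$ have $\rad(S_x)>H/D$. So if \eqref{eq:E} fails, then $E$ contains $D$ points with $\rad(S_x)\le H/D$. Let $S$ be the union of $S_*$ and the sets $S_x$ of these $D$ points. Then $\rad(S)\le17cH$ by \eqref{eq:Sstar}. By \eqref{eq:unit}, the images of these points under $\phi$ are $D$ distinct elements of $U_S$, each of height greater than $17c\epsilon H\ge\epsilon\rad(S)$. This contradicts Proposition \ref{prop:units}, and proves \eqref{eq:E}.

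\medskip\noindent\textbf{Interpolation.}
At most $(d+1)|E|$ points $x\in T_0$ have $x\in E$ or $f(x)\in E$. By \eqref{eq:m} and \eqref{eq:E}, there are thus $2d+1$ points $x\in T_0$ for which both $x$ and $f(x)$ lie in $T\setminus E$. Apply Lemma \ref{lem:interp} to $\phi f\phi^{-1}$ and the corresponding points $\phi(x)$, with $\eta=17c\epsilon H$. By \eqref{eq:eps} and the minimality of $h(f)$,
\[h(f)\le h(\phi f\phi^{-1})\le\frac{1+h(f)}{3[K:F]}+\delta\log((2d+1)!),\]
and hence
\[h(f)\le\frac1{2[K:F]}+\frac32\,\delta\log((2d+1)!).\]
If $K$ is a function field, then $\delta=0$ and $h(f)$ is an integer multiple of $1/[K:F]$. So $h(f)=0$, contrary to hypothesis. If $K$ is a number field, then $H\le H_0$. By \eqref{eq:orbit}, all $n$ points of $T$ then have height at most $2cH_0$, contrary to the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:UBC} and \ref{thm:Lang}]
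Let $n$ be as in Theorem \ref{thm:combined}. Preperiodic points satisfy \eqref{eq:small}, and a non-isotrivial map over a function field has $\hmin(f)>0$. So Theorem \ref{thm:UBC} holds with $B=n$.

For Theorem \ref{thm:Lang}, let $x\in\PP^1(K)$ have $\hat h_f(x)>0$. The $n$ points $x,f(x),\dots,f^{n-1}(x)$ are distinct, and have canonical height at most $d^{n-1}\hat h_f(x)$. If Theorem \ref{thm:combined} applies to $f$, then one of them violates \eqref{eq:small}, so
\[\hat h_f(x)>\frac{1+\hmin(f)}{nd^{n-1}}.\]
Otherwise $K$ is a function field, and after a conjugation over $K$ we have $h(f)=0$. Then $\hat h_f=h$ by Lemma \ref{lem:standard}(b), so
\[\hat h_f(x)\ge\frac1{[K:F]}=\frac{1+\hmin(f)}{[K:F]}.\]
Finally, if $f$ is a polynomial, then $\max\{1,\hcrit(f)\}\le c\,(1+\hmin(f))$ by Lemma \ref{lem:standard}(c). Both assertions of Theorem \ref{thm:Lang} therefore hold with $\kappa=\bigl(c\,nd^{n-1}[K:F]\bigr)^{-1}$.
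\end{proof}

\begin{rmk}
The coefficient $1+\epsilon$ in Conjecture \ref{conj:abcd} is far more than the argument requires. The proof of Proposition \ref{prop:units} gains a factor $\sqrt{\ell/3}$ from an equation with $\ell+2$ terms. Both theorems therefore remain true if $1+\epsilon$ is replaced by any coefficient $A_n$ with $A_n=o(\sqrt n)$ as the number $n$ of terms grows.
\end{rmk}

\end{document}
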